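# Stable bundles with prescribed Chern classes on threefolds, and the Douglas–Reinbacher–Yau conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an existence theorem for slope-stable vector bundles with all Chern classes prescribed, on every smooth projective threefold and uniformly in the rank. It implies the Douglas–Reinbacher–Yau conjecture at large volume on every simply connected Calabi–Yau threefold. We show that the conjecture is false without the large-volume hypothesis. In Picard number one and rank at least three, we determine the set of Chern classes of stable bundles to leading order.

## 1. Introduction

Let $X$ be a smooth projective complex threefold and $H$ an ample divisor. "Stable" means slope-stable with respect to $H$. Which Chern classes belong to stable bundles? On surfaces, every sufficiently large $c_2$ occurs (see [M, G]). On threefolds, stable sheaves are usually built from special geometry, such as an elliptic fibration [FMW] or a K3 fibration [AHS]. The construction then restricts both the Chern classes and the polarization.

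Call $v=(r,c_1,c_2,c_3)$ **admissible** if $r\ge2$, the $c_i\in H^{2i}(X,\mathbb Z)$ are algebraic classes, and
$$c_3\equiv(c_1+K_X)c_2\pmod 2,\qquad c_3\ge0\ \text{ if } r=2 .$$
The class of any reflexive sheaf of rank $r\ge2$ is admissible. The congruence comes from Riemann–Roch, and in rank two $c_3$ is the length of $\mathcal Ext^1(E,\mathcal O)$ [Ha, Ve]. Define $\delta\in H^4(X,\mathbb Q)$ and $\tau\in\mathbb Q$ by
$$\operatorname{ch}(v)\,e^{-c_1/r}=r-\delta+\tau .$$
If $c_1=0$, then $\delta=c_2$ and $\tau=c_3/2$.

**Conjecture** (Douglas–Reinbacher–Yau [DRY, Conjecture 1.1]). *Let $X$ be a simply connected Calabi–Yau threefold. Suppose that $v$ is admissible and that, for some real ample class $\omega$,*
$$\delta=r\Big(\omega^2+\frac{c_2(X)}{24}\Big),\qquad |\tau|<\frac{2^{7/2}}3\,r\omega^3 .$$
*Then $v$ is the class of a reflexive sheaf that is slope-stable for some polarization.*

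We have added admissibility and the absolute value, without which the statement fails for elementary reasons. On such $X$, algebraicity of the $c_i$ is automatic [Vo]. The physical derivation in [DRY] assumes large volume.

**Previous results.**

- Maruyama [M] constructed stable bundles of rank at least three with $c_2H$ arbitrarily large, without prescribing $c_2$ or $c_3$.
- Bănică and Putinar [BP] constructed algebraic bundles with prescribed Chern classes, without stability.
- Andreas and Curio [AC] treated the *weak* conjecture, which asks for a stable bundle with $c_1=0$ and leaves $c_3$ free. They proved it, up to finitely many exceptions in each rank $r\ge6$, for elliptic Calabi–Yau threefolds over certain del Pezzo surfaces ($r\ge4$ over $\mathbb P^1\times\mathbb P^1$).
- On an arbitrary Calabi–Yau threefold, Wu and Yau [WY] constructed stable reflexive sheaves of class $(r,0,nD^2,2nD^3)$, for $D$ very ample and $n\ge r$.

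**New results.**

**Theorem A.** *Let $(X,H)$ be any polarized smooth threefold. Fix $\gamma\in H^4(X,\mathbb R)$ and $b\ge1$. There is a constant $m=m(X,H,\gamma,b)$ such that every admissible class with*
$$\delta=r(\omega^2+\gamma),\qquad \omega-mH\ \text{nef},\qquad |\tau|\le b\,r\omega^3$$
*for some $\omega\in NS(X)_{\mathbb R}$ is the class of a stable reflexive sheaf. If $r\ge3$ or $c_3=0$, it is the class of a stable vector bundle.*

The constant does not depend on $r$ or $c_1$, and the direction of $\omega$ may approach the boundary of the ample cone. Taking $\gamma=c_2(X)/24$ gives the following.

**Corollary B.** *On every simply connected Calabi–Yau threefold there is an $m$ such that the conjecture and its weak form hold, in all ranks, whenever $\omega-mH$ is nef. In Picard number one, the conjecture has at most finitely many exceptions in each rank, up to twisting by line bundles.*

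**Theorem C.** *The conjecture and its weak form are false. There is a counterexample with $r=2$ and $c_1=c_3=0$.*

Away from the boundary of the ample cone, the range of $c_3$ is much larger than the conjecture predicts. Put $d=\delta H$, and let $s$ be the least degree $SH^2$ of a surface $S\subset X$.

**Theorem D.**

1. *Let $\mathcal C\subset NS(X)_{\mathbb R}$ be a closed cone whose nonzero elements are ample. There are $\epsilon,C>0$ such that every admissible class with $r\ge3$, $\delta=r\omega^2$, $\omega\in\mathcal C$, $d\ge Cr$ and $|\tau|\le\epsilon d^2$ is the class of a stable vector bundle. If $X$ has Picard number one, any $\epsilon<1/(2s)$ is allowed, with $C$ depending on $\epsilon$.*
2. *If $X$ has Picard number one, semistable reflexive sheaves of fixed rank satisfy $|\tau|\le d^2/(2s)+O(d^{5/3})$ as $d\to\infty$.*

Thus in Picard number one and fixed rank $r\ge3$, the region filled by stable bundles is $|\tau|\le(1+o(1))\,d^2/(2s)$. Sharp bounds in low rank were known on special threefolds such as $\mathbb P^3$ [Ha, S]. The rank one analogue of (2) is the Castelnuovo bound, known in a more precise form [LLPZ].

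Our constants are not made explicit, and we do not decide the conjecture at small volume for $r\ge3$.

**Conventions.** Fix a surface $S$ of degree $s$. It is reduced and irreducible. Replace $H$ by an even multiple so that it is very ample and two general members of $|H|$ meet in a smooth curve $\Gamma$ of genus $g\ge2$. Fix such a $\Gamma$ transverse to $S$. This rescaling does not change $d^2/s$. Let $\rho$ be the Picard number, and let $A_1,\dots,A_\rho$ be line bundles forming a basis of $NS(X)_{\mathbb R}$. A line bundle and its first Chern class get the same name.

For elements of $K_0(X)$, write $v\equiv v'$ if their ranks and integral Chern classes agree. This relation respects sums and twists by line bundles. Every admissible class comes from $K_0(X)$: combine line bundles with structure sheaves of curves and points, noting that $c_3(\mathcal O_x)=2$.

We use two standard facts.

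- *Fujita vanishing* [Laz, 1.4.35]. For a coherent sheaf $\mathcal F$ there is an $a$ such that $\mathcal F\otimes L$ is globally generated and has no higher cohomology whenever $L-aH$ is nef.
- *Hard Lefschetz.* Multiplication by a real ample class maps $NS(X)_{\mathbb R}$ isomorphically onto the span of the curve classes in $H^4(X,\mathbb R)$.

## 2. A construction of stable bundles

We use elementary transformations, as Maruyama did, and test stability on $\Gamma$. The use of nilpotent Higgs fields in the next proof is borrowed from the theory of very stable bundles [Lau].

**Lemma 2.1.** *Let $Z\subset\Gamma$ be any set of at least $(r+1)(2g-1)$ points. For general hyperplanes $W_x\subset\mathbb C^r$, $x\in Z$, the bundle*
$$E=\ker\Big(\mathcal O_\Gamma^r\to\bigoplus_{x\in Z}\mathbb C^r/W_x\Big)$$
*is stable.*

*Proof.* First, for general $(W_x)$, every $\vartheta\in\operatorname{End}(\mathbb C^r)\otimes H^0(K_\Gamma)$ whose value at each $x\in Z$ preserves $W_x$ is scalar. By semicontinuity it suffices to check one choice. Take $r+1$ hyperplanes in general position and use each at $2g-1$ or more points. A nonzero section of $K_\Gamma$ has only $2g-2$ zeros, so $\vartheta$ preserves all these hyperplanes everywhere. Hence it is scalar.

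Suppose that no member of the family is stable. Then a relative Quot scheme of destabilizing subbundles dominates the parameter space. By generic smoothness, a general $E$ has a nonzero proper subbundle $F$, with $\mu(F)\ge\mu(E/F)$, that extends along every tangent vector to the parameter space. So all Kodaira–Spencer classes map to zero in $H^1(\mathcal Hom(F,E/F))$.

Since $g\ge2$, Riemann–Roch gives a nonzero map $E/F\to F\otimes K_\Gamma$. It defines a nonzero nilpotent $\vartheta:E\to E\otimes K_\Gamma$, which annihilates all Kodaira–Spencer classes under Serre duality.

Near $x\in Z$, write $E=\langle ze_1,e_2,\dots,e_r\rangle$, where $z$ is a local coordinate, and write $\vartheta(e_i)=\sum_j\vartheta_{ji}e_j$. For $j\ge2$, the entry $\vartheta_{j1}$ has at most a simple pole and $\vartheta_{1j}$ vanishes at $x$. The other entries are regular. The deformation $e_j\mapsto e_j+\varepsilon e_1$ pairs with $\vartheta$ to give $\pm\operatorname{res}_x\vartheta_{j1}$, so this residue is zero.

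Thus $\vartheta$ is regular on $\mathcal O_\Gamma^r$ and preserves every $W_x$. It is therefore scalar, a contradiction. Since stability is open, the lemma follows. ∎

Let $V$ be a bundle of rank $r\ge3$ on $X$ that is trivial on $\Gamma$. Call a pair $(F,F')$ of bundles of equal rank **good** if

1. $F^*\otimes F'$ is globally generated, or else $F$ is a line bundle and $F'=F(S)$;
2. $V^*\otimes F'$ is globally generated;
3. $H^1(X,I_\Gamma\otimes V^*\otimes F')=0$ and $H^1(\Gamma,F|_\Gamma)=0$.

**Proposition 2.2.** *Let $(F_j,F_j')$ be finitely many good pairs, at most one of which uses the second alternative in (1). Assume that*
$$\sum_j\big(c_1(F_j')-c_1(F_j)\big)\cdot\Gamma\ge(r+1)(2g-1).$$
*Then $[V]+\sum_j([F_j]-[F_j'])$ is the class of a stable vector bundle.*

*Proof.* Choose general maps $\phi_j:F_j\to F_j'$ and $\psi:V\to\bigoplus F_j'$. For the exceptional pair, take $\phi_j$ to be the equation of $S$. Consider
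$$\Psi=(\psi,\oplus\phi_j):V\oplus\bigoplus F_j\longrightarrow\bigoplus F_j' .$$

Fix $x\in X$. The condition that the general maps $\phi_j(x)$ have coranks $k_j$ has codimension $\sum k_j^2\ge\sum k_j$. If the total corank is $k\ge1$, failure of $\psi(x)$ to surject onto the cokernel imposes $\max(r-k+1,0)$ further conditions. So $\Psi(x)$ fails to be surjective in codimension at least $r+1\ge4$ for $x\notin S$, and at least $r\ge3$ for $x\in S$. Hence a general $\Psi$ is surjective everywhere. Its kernel $E$ is a bundle of the required class.

By Bertini, the determinants of the $\phi_j|_\Gamma$ have simple, pairwise disjoint zeros. Let $Z$ be the set of all these zeros. Then $E|_\Gamma$ is the kernel of the map $\mathcal O_\Gamma^r\to\bigoplus_{x\in Z}\mathbb C_x$ induced by $\psi$. By (3), every such map comes from some $\psi$. So $E|_\Gamma$ is stable by Lemma 2.1. By openness, $E$ is stable on a general complete intersection of class $H^2$, and therefore $E$ is stable. ∎

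## 3. Theorem A in rank at least three

We build a class that matches $v$ to leading order, and then absorb the error exactly.

In §§3–4, $O(1)$ denotes a number or class bounded independently of $r$, $\omega$ and $v$. Classes of degree two are taken in $NS(X)_{\mathbb R}$. The constant $m\ge1$ is chosen last.

A line bundle has **level** $t$ if its class is $t\omega+O(1)$. Line bundles of every real level exist, and all levels used will be bounded. A line bundle whose level is at least a fixed positive constant satisfies any fixed Fujita bound once $m$ is large.

If $\alpha$ is a bounded divisor class, then $aH\pm\alpha$ is nef for some constant $a$. Therefore
$$\alpha\omega^2=O(H\omega^2),\qquad \omega=O(H^2\omega),\qquad 1\le H^2\omega\le H\omega^2\le\omega^3/m .$$
Call an even cohomology class $(0,\xi_1,\xi_2,\xi_3)$ **small** if
$$\xi_1/r=O(1),\qquad \xi_2/r=\omega\cdot O(1)+O(1),\qquad \xi_3/r=O(H\omega^2).$$
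Call a $K$-class small if its Chern character is small. Smallness is preserved by sums of boundedly many terms and by multiplication by $e^{t\omega+O(1)}$. Also, $r(e^{t\omega+O(1)}-e^{t\omega})$ is small.

**Lemma 3.1** (absorption). *There are an integer $M$ and a finite set $\mathcal G\ni\mathcal O_X$ of bundles, depending only on $(X,H)$, with the following property. Fix $t$ and $\eta>0$. Every small $\xi\in K_0(X)$ satisfies $\xi\equiv[F]-[F']$, where $F$ and $F'$ have rank $Mr$ and are direct sums of bundles $G\otimes L$, with $G\in\mathcal G$ and $L$ of level in $[t-2\eta,t+2\eta]$.*

The point is that $M$ depends neither on $\eta$ nor on the constants in the smallness of $\xi$. The constants in the levels may depend on both.

*Proof.* By hard Lefschetz, $H\cdot NS(X)$ has finite index in the group of algebraic classes in $H^4(X,\mathbb Z)$. Choose a finite set $\Xi\subset K_0(X)$ of classes of rank zero with $c_1=0$ whose second Chern classes represent all cosets. Include in $\Xi$ the classes $n[\mathcal O_x]$ for $0\le n<H^3$. Write each member of $\Xi$ as a difference of two bundles, and let $\mathcal G$ consist of these bundles and $\mathcal O_X$.

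Fix a line bundle $R$ of level $t$. For line bundles $D_i$, put
$$\langle D_1,\dots,D_k\rangle=[R]\prod_{i=1}^k([D_i]-1).$$
For $k=1$ this class has $c_1=D_1$. For $k=2$ it has $c_1=0$ and $c_2=-D_1D_2$. For $k=3$ it is equivalent to $(D_1D_2D_3)[\mathcal O_x]$. We subtract such classes from $\xi$ in three stages. The remainder stays small throughout.

*Degree one.* Since $c_1(\xi)=O(r)$, it is a sum of $r$ bounded integral classes $D_i$. Subtract $\sum\langle D_i\rangle$. Now $c_1=0$.

*Degree two.* We have $\operatorname{ch}_2/r=\omega\sum_{i=1}^\rho\alpha_iA_i+O(1)$ with bounded real $\alpha_i$. Choose a constant positive integer $a$ with $|\alpha_i|\le a\eta$, and choose $D_i$ of level $\alpha_i/a$. Subtract $r\sum_i\langle aA_i,D_i\rangle$.

Now $c_2=O(r)$. Hence $c_2=c_2(\xi_0)-H\sum_{i=1}^rD_i'$, with $\xi_0\in\Xi$ and bounded integral classes $D_i'$. Subtract $[R]\xi_0+\sum\langle H,D_i'\rangle$. Now $c_1=c_2=0$.

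*Degree three.* By Riemann–Roch, the remainder is equivalent to $n[\mathcal O_x]$ for an integer $n$, and $n=O(rH\omega^2)$. Choose a constant positive integer $a'$ with $|n|\le ra'\eta^2H\omega^2$. Take $D$ of level $\eta$ and $D'$ of level $n/(ra'\eta H\omega^2)$. Subtracting $r\langle a'H,D,D'\rangle$ replaces $n$ by $n'=O(rH^2\omega)$.

Next take a large constant integer $a''$ and $D''$ of level $n'/(ra''H^2\omega)\in[-\eta,\eta]$. Subtracting $r\langle a''H,H,D''\rangle$ leaves $n''=O(r)$. Write $n''=n_0+H^3\sum_{i=1}^rn_i$, with $0\le n_0<H^3$ and bounded integers $n_i$. Subtracting $n_0[R][\mathcal O_x]+\sum\langle H,H,n_iH\rangle$ leaves zero.

We used $(\rho+5)r$ brackets and two members of $\Xi$. Expand them and collect the positive and negative terms in $F$ and $F'$. All levels lie in $[t-2\eta,t+2\eta]$. The common rank is at most $Mr$, for an $M$ depending only on $\rho$ and $\mathcal G$. Add copies of $R$ to both bundles to make the rank exactly $Mr$. ∎

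**Proposition 3.2.** *Let $v$ be admissible with $r\ge3$, $\delta=r(\omega^2+\gamma)$ and $\tau=yr\omega^3$, where $-b\le y\le1$. If $\omega-mH$ is nef and $m$ is large, there is a line bundle $B$ such that $v\otimes B^{-1}$ is equivalent to a class satisfying the hypotheses of Proposition 2.2.*

*Proof.* **The leading-order problem.** Put $k=\lfloor r/3\rfloor$ and $\kappa=k/r\in[1/5,1/3]$. For small $\theta>0$ and $9\le\lambda\le\theta^{-2/3}$, put $\sigma=(M+1)\theta$ and
$$\Phi(x)=1-6\kappa p^2x^2+10\kappa p^3x^3-(e^{\theta x}-1)(Me^{9x}+e^{\lambda x})\in\mathbb R[x]/(x^4).$$
For $0\le p\le1$, expansion gives
$$\Phi(x)e^{\sigma x}=1-(6\kappa p^2+a)x^2+\big(10\kappa p^3-\tfrac12\theta\lambda^2+O(\theta)\big)x^3 .$$
Here $a=\theta\lambda+O(\theta)=O(\theta^{1/3})$ is independent of $p$, and the implied constants depend only on $M$.

Set $p=\sqrt{(1-a)/(6\kappa)}$. It lies in $(1/2,1)$ for small $\theta$. The coefficient of $x^3$ is now a continuous function of $\lambda$. As $\theta\to0$, its value at $\lambda=9$ tends to $10/(6\sqrt{6\kappa})\ge10/(6\sqrt2)>1$, and its value at $\lambda=\theta^{-2/3}$ tends to $-\infty$. We may therefore fix $\theta$, depending only on $M$ and $b$, so that for every $\kappa$ and $y$ some $\lambda$ gives
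$$\Phi(x)e^{\sigma x}=1-x^2+yx^3. \tag{3.1}$$

**The bundle $V$.** Four general cubics on $\mathbb P^3$ define a rank three bundle
$$U=\operatorname{coker}\big(\mathcal O(-4)\to\mathcal O(-1)^4\big).$$
The cubics restrict to a basis of the cubic forms on the line $x_2=x_3=0$, so $U$ is trivial on that line. The Koszul complex gives
$$0\to\mathcal O(-8)\to\mathcal O(-5)^4\to\mathcal O(-2)^6\to U^*\to0. \tag{3.2}$$

Choose $P$ of level $p$. For large $m$, $P$ is very ample and $I_\Gamma\otimes P$ is globally generated. Two general sections of $P$ and two general sections of $I_\Gamma\otimes P$ have no common zero. They define $f:X\to\mathbb P^3$ mapping $\Gamma$ into the line. Hence
$$V=(f^*U)^{\oplus k}\oplus\mathcal O^{\oplus(r-3k)}$$
is trivial on $\Gamma$. Its Chern character is $r-6kP^2+10kP^3$.

**The exact class.** Choose line bundles $L,Q,L',Q'$ of levels $9,\ 9+\theta,\ \lambda,\ \lambda+\theta$. Choose $B$ of class $c_1/r+\sigma\omega+O(1)$. Put
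$$w=[V]+Mr([L]-[Q])+r([L']-[Q']).$$
Then $\operatorname{ch}(w)-r\Phi(\omega)$ is small. By (3.1), so is $\operatorname{ch}(v\otimes B^{-1})-r\Phi(\omega)$. Apply Lemma 3.1 to $v\otimes B^{-1}-w$, with $t=9+\theta/2$ and $\eta=\theta/8$. Regrouping gives
$$v\otimes B^{-1}\equiv[V]+\big([L^{\oplus Mr}]-[F']\big)+\big([F]-[Q^{\oplus Mr}]\big)+\big([L'^{\oplus r}]-[Q'^{\oplus r}]\big).$$

In each of these three pairs, the levels in the second bundle exceed those in the first by at least $\theta/4$. All levels are at least $9>8p+1$. Apply Fujita vanishing to the finitely many sheaves $G_1^*\otimes G_2$, $G\otimes I_\Gamma$ and $G|_\Gamma$, for $G,G_i\in\mathcal G$, and use the pullback of (3.2). This shows that all three pairs are good for large $m$.

Each pair contributes nonnegative degree on $\Gamma$. For large $m$, the last contributes at least $4gr\ge(r+1)(2g-1)$. ∎

Propositions 3.2 and 2.2 prove Theorem A for $r\ge3$ and $\tau\le0$. Dualizing gives the case $\tau>0$.

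## 4. Theorem A in rank two

In this section line bundles are written additively. Let $N$ be a line bundle with $H^1(-N)=H^2(-N)=0$. An **$N$-curve** is a Cohen–Macaulay curve $Y\subset X$, generically a local complete intersection, together with a section of $\omega_Y(-K_X-N)$ whose cokernel has finite length $n(Y)$.

The Hartshorne–Serre correspondence [Ha, Theorem 4.1; Ve] associates to it a reflexive sheaf
$$0\to\mathcal O\to E_Y\to I_Y(N)\to0,\qquad c_2(E_Y)=[Y],\quad c_3(E_Y)=n(Y).$$
This sheaf is locally free exactly when $n(Y)=0$. Conversely, a section of a rank two reflexive sheaf of determinant $N$ that vanishes in codimension two defines an $N$-curve. Disjoint unions of $N$-curves are $N$-curves, and both invariants add.

We first realize all admissible classes without requiring stability. For $c_3=0$ this is due to Bănică and Putinar [BP], and we follow their use of Ferrand's multiple structures.

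**Lemma 4.1.** *Let $J$ be a line bundle. Every admissible class $(2,J,\beta,n)$ is the class of a reflexive sheaf of determinant $J$.*

*Proof.* Put $N=J-4jH$ and $T=-K_X-N$, with $j\gg0$. It suffices to find an $N$-curve with $[Y]=\beta+2jH(2jH-J)$ and $n(Y)=n$, and to take $E_Y(2jH)$. Let $C$ be a smooth connected curve with ideal $I$.

*Double curves.* Put $L=\omega_C(T)$. For large $j$ there is a surjection $I/I^2\to L$. Its kernel $I_2/I^2$ defines a local complete intersection $Y$ of class $2[C]$. By duality, $\omega_Y(T)$ is an extension of $\mathcal O_C$ by $L$. Since $H^1(L)=0$, the section $1$ lifts to a generator. So $n(Y)=0$.

*Triple curves.* Let $Z\subset C$ be a reduced divisor, possibly empty, with $\deg Z\equiv(J+K_X)C\pmod2$. Choose $L$ with $L^{\otimes2}=\omega_C(T-Z)$, and define $I_2$ by a surjection $I/I^2\to L$. The sequence of bundles on $C$
$$0\to L^{\otimes2}\to I_2/II_2\to\det(I/I^2)\otimes L^{-1}\to0$$
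splits for large $j$. The inclusion $L^{\otimes2}\subset L^{\otimes2}(Z)$ therefore extends to a surjection $I_2/II_2\to L^{\otimes2}(Z)$.

Its kernel defines a Cohen–Macaulay curve $Y$ of class $3[C]$, which is a local complete intersection away from $Z$. The sheaf $\mathcal O_Y$ has graded pieces $\mathcal O_C,\ L,\ L^{\otimes2}(Z)$. By duality, $\omega_Y(T)$ has quotient $\mathcal O_C$ and further graded pieces $L(Z),\ L^{\otimes2}(Z)$. The section $1$ lifts and generates away from $Z$. Comparing Euler characteristics gives $n(Y)=\deg Z$.

Both constructions work with a single $j$ when $C$ varies in a bounded family.

*Choice of curves.* Every $K$-class is the class of a bundle minus a sum of bundles $\mathcal O(aH)$. So there is an ample globally generated bundle $G$ of rank at least two with $c_2(G)\equiv\beta\pmod{\mathbb ZH^2}$. The degeneracy locus of $\operatorname{rk}G-1$ general sections is a smooth curve $C$ of class $c_2(G)$. It is connected by the Fulton–Lazarsfeld theorem [Laz, 7.2.1]. In the same way choose $C'$ disjoint from $C$, with $[C']\equiv-\beta\pmod{\mathbb ZH^2}$.

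Triple $C$ with $\deg Z=n$. This is possible because the class is admissible and $H$ is even. Double $C'$. Fix $a$ with $aH-J$ very ample, and double $j$ general complete intersections of class $H(aH-J)$. The class still missing is a large multiple of $H^2$. Supply it by double and triple structures, with $Z=\emptyset$, on general complete intersections of class $H^2$. ∎

Stability will come from deforming a non-reflexive sheaf, in the spirit of [G, WY].

**Lemma 4.2.** *Let $Y=Y_0\sqcup Y_1$ be a disjoint union of $N$-curves with $E_{Y_0}$ stable. After multiplying the section on $Y_1$ by a general scalar, $E_Y$ is stable.*

*Proof.* Varying the scalar gives a flat family of extensions of $I_Y(N)$ by $\mathcal O$. At zero, the extension is the preimage of $I_Y(N)\subset I_{Y_0}(N)$ in $E_{Y_0}$. It agrees with $E_{Y_0}$ in codimension one, so it is stable. Stability is open. ∎

**Proof of Theorem A for $r=2$.** After twisting, we may assume $c_1=J$ for one of finitely many fixed line bundles $J$. Then $c_2=2\omega^2+O(1)$ and $0\le c_3\le4b\omega^3$.

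There is a stable rank two bundle $G_0$ of determinant $J$. To see this, take very ample $D_1,D_2$ with $N_1=D_1+D_2\equiv J\pmod 2$. Divisors of degree at most $N_1H^2/2$ form a bounded family. So none of them contains a union $Y$ of sufficiently many general complete intersections of type $(D_1,D_2)$. The bundle $E_Y$ of this $N_1$-curve is then stable, and a twist of it is $G_0$.

Fix $\nu>0$ with $(2\rho+7)\nu^2\le1/2$. Choose $B$ of level $\nu$ and put $N=2B+J$. It is ample for large $m$, so Kodaira vanishing applies. Say that a class has **size** $t$ if it equals $t\omega^2+\omega\cdot O(1)+O(1)$.

If $G$ is reflexive of rank two and determinant $J$, and $G(B)$ is globally generated, a general section gives an $N$-curve with
$$[Y]=c_2(G)+B(B+J),\qquad n(Y)=c_3(G). \tag{4.1}$$
In particular, $G_0$ gives a curve $Y_0$ of size $\nu^2$. We use three further kinds of curves.

**(I)** Let $D_1,D_2$ be very ample, with $D_1+D_2-N$ trivial or very ample. Their complete intersection is an $N$-curve with $[Y]=D_1D_2$ and $n(Y)=D_1D_2(D_1+D_2-N)$.

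**(II)** Let $D_1,D_2,D_3$ be very ample, with levels in $[0,\nu/2]$ and $\sum D_i=J+2W$. Take a general cokernel $G=\operatorname{coker}(\mathcal O\to\bigoplus\mathcal O(D_i))(-W)$. Then $G(B)$ is globally generated. By (4.1) we get a curve with $n(Y)=D_1D_2D_3$ and size in $[0,2\nu^2]$.

**(III)** Let $A$ be bounded. Let $D$ have level $t\in[0,\nu/2]$, with $D$ and $D+J$ very ample. General sections $x_1,x_2$ of $D$ and $y_1,y_2$ of $D+J$ define a monad
$$\mathcal O(-D)\xrightarrow{(x_1,x_2,y_1,y_2)}\mathcal O^2\oplus\mathcal O(J)^2\xrightarrow{(y_1,y_2,-x_1,-x_2)}\mathcal O(D+J).$$
Its cohomology bundle $G_+$ has determinant $J$ and $c_2=D(D+J)$. The Koszul complex of the second map shows that $G_+(B)$ is globally generated. The same holds for $G_-=\mathcal O(A-D)\oplus\mathcal O(D-A+J)$. Together they give two curves with $n=0$ and total class
$$2B(B+J)+A(2D-A+J)=2B(B+J)+2tA\omega+O(1).$$

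We now choose boundedly many such curves, in addition to $Y_0$, whose invariants sum to $(c_2,c_3)$ up to a bounded error.

*Step 1: the bulk of $c_3$.* There is a constant $C\ge1$, depending only on $(X,H)$, with this property: for each $t\ge0$, every class in $NS/2NS$ contains a very ample $D(t)$ such that $D(t)-t\omega$ and $t\omega+CH-D(t)$ are nef. Put $\eta=\nu/(4C)$.

Use curves of type (I) with levels $\eta^3/(2\lambda^2)$ and $\lambda$, where $\lambda$ is a large constant. For large $m$, each has $\eta^3\omega^3/3\le n(Y)\le\eta^3\omega^3$. At most $12b/\eta^3$ of them reduce the missing part $n$ of $c_3$ to the interval $[0,\eta^3\omega^3]$. Their total size is at most $6b/\lambda\le1/2$.

*Step 2: the rest of $c_3$.* Suppose $D_1,D_2$ are very ample and $n>CD_1D_2H$. Put
$$t=\frac{n-CD_1D_2H}{D_1D_2\omega},$$
and take $D_3=D(t)$ in the parity class required for (II). Then $0\le n-D_1D_2D_3\le CD_1D_2H$.

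Let $D=D(\eta)$. Apply this successively to $(D_1,D_2)=(D,D),(D,H),(H,H)$, skipping a step if $n\le CD_1D_2H$ already. For large $m$, both $D-\eta\omega$ and $2\eta\omega-D$ are nef. So the three values of $t$ are at most $\eta$, $2C\eta$ and $2C\eta$, and hence at most $\nu/2$. These at most three curves of type (II) leave $0\le n\le CH^3$.

*Step 3: the bulk of $c_2$.* Subtract from $c_2$ the classes of the curves chosen so far, including $Y_0$, and also $2\rho B(B+J)$. The result has some size $z\in[1,2]$. Put $q=\lceil2/\nu^2\rceil$ and solve $qu(2\nu-u)=z$ with $1/(2q\nu)\le u\le\nu$. Add $q$ curves of type (I), with $D_1$ of level $u$ and $D_2=N-D_1$. They have $n(Y)=0$. The remainder is now $\omega\sum_{i=1}^\rho\alpha_iA_i+O(1)$, with bounded $\alpha_i$.

*Step 4: the rest of $c_2$.* For each $i$, add a pair of type (III) with $A=\pm aA_i$ and $t=|\alpha_i|/(2a)$. Here $a$ is a large constant integer and the sign is that of $\alpha_i$. These pairs account for the reserved class $2\rho B(B+J)$ and for $\omega\sum\alpha_iA_i$.

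Now $\beta=c_2-\sum[Y]$ and $n=c_3-\sum n(Y)\ge0$ are bounded, so they lie in a fixed finite set. The class $(2,J,\beta,n)$ is admissible, because $n(Y)\equiv(J+K_X)[Y]\pmod 2$ for every $N$-curve. Lemma 4.1 supplies a sheaf $G_*$ of this class, from a fixed finite list. For large $m$, $G_*(B)$ is globally generated. Add its curve (4.1).

The curves can be chosen disjoint. Choose the curve of $G_*$ first. Each later curve can avoid any given curve, since the singular points of the sheaves in (II) can be chosen off it.

The union $Y$ has $[Y]=c_2+B(B+J)$ and $n(Y)=c_3$. Thus $E_Y(-B)$ has class $v$, and it is stable by Lemma 4.2. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem C

Let $X$ be the Gross–Popescu threefold $V^1_{8,y}$ for general $y$. We use the following facts [GP, §1].

- $X$ is a simply connected Calabi–Yau threefold, and a small resolution of a nodal intersection of four quadrics in $\mathbb P^7$.
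- $X$ is fibred over $\mathbb P^1$ in abelian surfaces, and the exceptional curves $e$ are sections.
- $\operatorname{Pic}X=\mathbb Zh\oplus\mathbb ZA$, where $h$ is the hyperplane class and $A$ is the fibre class.
- $h^3=h^2A=16$, $A^2=0$ and $c_2(X)h=64$.

It follows that $c_2(X)A=0$, and that the ample classes are the $xh+yA$ with $x,y>0$.

Put $c_2=[e]+hA$, so that $c_2A=1$ and $c_2h=16$. For $\omega=xh+yA$, the equation $c_2=2(\omega^2+c_2(X)/24)$ becomes
$$32x^2=1,\qquad 32x^2+64xy+\tfrac{16}3=16 .$$
It has a solution with $x,y>0$. So $(2,0,c_2,0)$ satisfies the hypotheses of the conjecture. The class $\omega$ is irrational, which [DRY] and [AC] allow, although the restatement in [WY] does not.

Suppose that $E$ is a rank two reflexive sheaf with $c_1=0$, this $c_2$ and arbitrary $c_3$, and that $E$ is semistable for $h+tA$ with $t>0$. Its restriction $\bar E$ to the geometric generic fibre is a self-dual bundle with Chern character $(2,0,-1)$.

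Some $P\in\operatorname{Pic}^0$ of this fibre maps nontrivially to $\bar E$. Otherwise, by Serre duality, all twists of $\bar E$ by $\operatorname{Pic}^0$ would have only $H^1$. The Fourier–Mukai transform of $\bar E$ would then be, up to shift, a line bundle with Chern character $(1,0,-2)$, which is impossible.

Let $L\subset\bar E$ be the saturation of $P$, with quotient $I_Z\otimes L^{-1}$. Either $L$ has positive degree, or $L=P$ and $Z$ is a single point. In both cases, every Galois conjugate of $L$ maps to zero in the quotient. So $L$ descends to the generic fibre and extends to a saturated subsheaf $\mathcal O(ah+a'A)\subset E$ with $a\ge0$.

If $a=0$, then $\bar E$ is an extension of $I_Z$ by $\mathcal O$, where $Z$ is a point. By Serre duality, $\dim\operatorname{Ext}^1(I_Z,\mathcal O)=h^1(I_Z)=h^1(\mathcal O)$. So every such extension comes from $H^1(\mathcal O)$ and splits locally. This contradicts the local freeness of $\bar E$.

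If $a\ge1$, semistability gives $a(1+2t)+a'\le0$, so $a'\le-a-1$. Then
$$c_2h\ge-(ah+a'A)^2h=-16a^2-32aa'\ge16a^2+32a\ge48 .$$
This contradicts $c_2h=16$. ∎

## 6. Proof of Theorem D

### Existence

After dualizing and twisting, assume that $\tau\le0$ and $c_1/r=O(1)$. Put $x=d/r$, which we take large, and set
$$\ell=\Big\lceil\max\big(\sqrt{2|\tau|/s},\ x^{2/3}\big)\Big\rceil,\qquad v'=v+[\mathcal O_S(\ell H)].$$
The invariants of $v'$ are
$$\delta'=\delta-\ell SH+O(1),\qquad \tau'=\tau+\tfrac12s\ell^2+O(\ell+x)=O(d+x^{4/3}).$$

By hard Lefschetz, squaring is an open map on the ample cone. Also $\ell/d\le\sqrt{2\epsilon/s}+o(1)$ as $x\to\infty$. So for small $\epsilon$ we have $\delta'=r\omega'^2$, with $\omega'/\sqrt x$ in a fixed compact set of ample classes. In Picard number one this holds for every $\epsilon<1/(2s)$, because
$$\delta'H/d\ge1-\sqrt{2\epsilon s}-o(1).$$

It follows that $\tau'=o(r\omega'^3)$, uniformly in $r$. So Proposition 3.2 applies to $v'$, with $\gamma=0$ and $b=1$. The line bundles $B$ and $P$ in its proof have classes $O(\sqrt x)$.

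Since $\ell\ge x^{2/3}$, Fujita vanishing and (3.2) show that the pair $\big(B^{-1}(\ell H-S),\,B^{-1}(\ell H)\big)$ is good. Add it to the three pairs for $v'$. Proposition 2.2 then gives a stable bundle of class $v\otimes B^{-1}$. This proves (1).

### The upper bound

The argument combines Hartshorne's reduction along unstable surfaces [Ha] with Bogomolov's inequality. Assume $\rho=1$, and let constants depend also on $r$. Write $h=H^3$, $\deg F=H^2c_1(F)$ and $q(F)=H\operatorname{ch}_2(F)$.

If $F$ is torsion-free with $\mu_{\max}(F)\le0$, Bogomolov's inequality for its Harder–Narasimhan factors gives
$$2h\,q(F)\le|\mu_{\min}(F)|\,|\deg F|\le(\deg F)^2. \tag{6.1}$$

Let $E$ be semistable and reflexive, twisted so that $-rh<\deg E\le0$. Then $-d\le q(E)\le-d+O(1)$ and $\tau=\operatorname{ch}_3(E)+O(d)$.

Put $R=d^{2/3}$. Among the rank $r$ subsheaves $F\subset E$ with $\deg F\ge-\sqrt d$, maximize
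$$\varphi(F)=q(F)+R\deg F .$$
The maximum exists by (6.1). Among the maximizers choose $F$ maximal under inclusion, and put $e=-\deg F$. From $\varphi(F)\ge\varphi(E)$ and (6.1) we get
$$e=O(d^{1/3}),\qquad -d\le q(F)\le O(d^{2/3}).$$
We bound $\operatorname{ch}_3$ separately for $F$ and for $G=E/F$.

**The subsheaf.** Put $k=\lceil2R\rceil$. We claim that $\operatorname{Ext}^1(F,\mathcal O(-kH))=0$ for large $d$. Suppose that
$$0\to\mathcal O(-kH)\to\tilde F\to F\to0$$
does not split. Applying (6.1) to $\tilde F$ gives
$$|\mu_{\min}(\tilde F)|\ge\frac{k^2h^2-2dh}{kh+e}\ge kh-O(d^{1/3}).$$
All slopes of $\tilde F$ are nonpositive and its degree is $-kh-e$. So its last Harder–Narasimhan quotient $Q$ has rank one, and $F'=\ker(\tilde F\to Q)$ has degree $O(d^{1/3})$.

The map $\mathcal O(-kH)\to Q$ is nonzero, since $\mu_{\min}(F)\ge-e$. Hence $F'$ embeds in $F$, with $F/F'=Q/\mathcal O(-kH)$. Write $Q=I_Z(D-kH)$, with $D$ effective and $Z$ of codimension at least two. If $D=0$, the extension splits. So $e'=DH^2>0$, and $e'=\deg F-\deg F'=O(d^{1/3})$. Therefore
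$$q(F/F')\le-ke'+\frac{e'^2}{2h}<-Re' .$$
This gives $\varphi(F')>\varphi(F)$, a contradiction. The claim follows.

By Serre duality, $H^2(F(K_X+kH))=0$. The Le Potier–Simpson estimate [HL, §3.3] then gives
$$\chi(F(K_X+kH))\le h^0(E(K_X+kH))\le\tfrac16rhk^3+O(k^2).$$
By Riemann–Roch,
$$\operatorname{ch}_3(F)\le O\big(k^2(1+e)+kd\big)=O(d^{5/3}). \tag{6.2}$$

**The quotient.** By the choice of $F$, every nonzero subsheaf $G'\subset G$ satisfies $q(G')+R\deg G'<0$. So $G$ is zero or pure of dimension two. Let $G_i$ be its Harder–Narasimhan factors for the slope $q/\deg$, and put $e_i=\deg G_i$ and $q_i=q(G_i)$. Then
$$e_i\ge s,\qquad q_i<0,\qquad \sum e_i=O(d^{1/3}),\qquad \sum|q_i|\le d+O(d^{2/3}).$$

Let $\pi$ be a linear projection to $\mathbb P^2$ whose centre misses the support of $G_i$. Then $\pi_*G_i$ is torsion-free of rank $e_i$ and has the same Hilbert polynomial as $G_i$. The module structure of $G_i$ is given by the remaining coordinates, which act as maps $\pi_*G_i\to(\pi_*G_i)(1)$.

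If two consecutive Harder–Narasimhan slopes of $\pi_*G_i$ differed by more than $1$, these maps would preserve the corresponding subsheaf. That subsheaf would destabilize $G_i$. So all slopes lie within $e_i$ of their mean $\mu_i$, and Bogomolov's inequality gives
$$\operatorname{ch}_2(\pi_*G_i)\le\tfrac12e_i\mu_i^2+\tfrac12e_i^3 .$$
Comparing Hilbert polynomials gives $\mu_i=q_i/e_i+O(1)$ and $\operatorname{ch}_3(G_i)=\operatorname{ch}_2(\pi_*G_i)+O(|q_i|+e_i)$. Hence
$$\operatorname{ch}_3(G)\le\sum_i\frac{q_i^2}{2e_i}+O(d)\le\frac{d^2}{2s}+O(d^{5/3}).$$

Together with (6.2), this bounds $\tau(E)$ from above. Finally, $\tau(E)+\tau(E^*)$ is the length of $\mathcal Ext^1(E,\mathcal O)$, which is nonnegative. So the upper bound for $E^*$ gives the lower bound for $E$. ∎
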